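\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Obstructions to lifting log del Pezzo surfaces]{The three obstructions to lifting log del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14J26, 14G17; Secondary 14J17, 14D15}
\keywords{log del Pezzo surface, rational homology projective plane, lifting to characteristic zero, line configuration, root lattice}

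\begin{abstract}
A complex log del Pezzo surface of Picard number one has at most $4$ singular points. This bound fails in small characteristic, where a log del Pezzo surface and its exceptional curves need not lift to the Witt vectors. We determine exactly when they lift, in every characteristic and for every Picard number. A lifting exists unless the minimal resolution dominates one of three surfaces: the plane blown up in the Fano configuration in characteristic $2$, in the M\"obius--Kantor configuration in characteristic $3$, or in the Perles configuration in characteristic $5$.

The same criterion holds for every log smooth surface pair whose log canonical divisor is not pseudoeffective. For these pairs, liftability modulo $p^2$, liftability to the Witt vectors and the vanishing of the obstruction space are equivalent.
\end{abstract}

\maketitle

\section{Introduction}

A log del Pezzo surface is a normal projective surface with log terminal singularities and ample anticanonical divisor. Over $\mathbb{C}$, those of Picard number one are the rational homology projective planes with quotient singularities and negative canonical class. Belousov \cite{Bel} proved that they have at most $4$ singular points. Hwang and Keum \cite{HK} obtained the same bound, with one exception, when the canonical class is nef.

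In characteristic $p>0$ the picture changes. For $p=2$ a log del Pezzo surface of Picard number one can have arbitrarily many singular points \cite{KM}, and Kawamata--Viehweg vanishing fails on some log del Pezzo surfaces for $p=2,3,5$ (\cite{CT}, \cite{Ber}, \cite{ABL}). Neither phenomenon occurs if the surface is \emph{log liftable}, that is, if its minimal resolution lifts to the ring $W(k)$ of Witt vectors together with the exceptional curves. So one wants to know which surfaces are log liftable.

Several cases are known. Cascini, Tanaka and Witaszek \cite{CTW} treated large $p$. Lacini \cite{La} classified log del Pezzo surfaces of Picard number one for $p>3$ and deduced that they lift for $p>5$; see also \cite{ABL}. Building on this, Kawakami \cite{Kaw} proved that surface pairs of negative log Kodaira dimension lift for $p>5$, and Nagaoka \cite{Na} listed the non-liftable surfaces of Picard number one for $p=5$. For $p=2,3$, Kawakami and Nagaoka \cite{KN} settled the case of rational double points. Palka and Pe{\l}ka \cite{PP} have classified large classes of surfaces of Picard number one in all characteristics.

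In this paper we give the complete answer. It involves three classical configurations of points and lines, recalled in \S2. For $p=2,3,5$, the configuration in Table \ref{tab} has exactly one realization in characteristic $p$, up to projective equivalence. Let $X_p$ be the blow-up of $\PP^2$ at its points, and let $B_p$ be the sum of the proper transforms of its lines. The symbol $[3]$ denotes an isolated $(-3)$-curve.

\begin{table}[ht]
\caption{}\label{tab}
\renewcommand\arraystretch{1.3}
\begin{tabular}{|c|l|c|c|}
\hline
$p$ & configuration & number of points & dual graph of $B_p$\\
\hline
$2$ & Fano & $7$ & $7\sA_1$\\
$3$ & M\"obius--Kantor & $8$ & $4\sA_2$\\
$5$ & Perles & $9$ & $2\sA_4+[3]$\\
\hline
\end{tabular}
\end{table}

A \emph{log smooth pair} $(Y,D)$ consists of a smooth projective surface and a reduced simple normal crossing divisor. A lifting of the pair is a smooth lifting of $Y$ together with a flat lifting of each component of $D$. We say that $(Y,D)$ \emph{dominates} $(X_p,B_p)$ if $p\in\{2,3,5\}$ and there is a birational morphism $g:Y\to X_p$ with $B_p\le g_*D$.

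\begin{theorem}\label{main}
Let $(Y,D)$ be a log smooth pair over an algebraically closed field $k$ of characteristic $p>0$. Assume that $K_Y+D$ is not pseudoeffective. Then the following are equivalent.
\begin{enumerate}
\item $H^2(Y,T_Y(-\log D))=0$.
\item $(Y,D)$ lifts to $W(k)$.
\item $(Y,D)$ lifts to $W_2(k)=W(k)/p^2$.
\item $(Y,D)$ does not dominate $(X_p,B_p)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $S$ be a log del Pezzo surface over $k$, of any Picard number, with minimal resolution $Y$. Then $S$ fails to be log liftable if and only if $p\le5$ and there is a birational morphism $Y\to X_p$. If there is no such morphism, then the following hold.
\begin{enumerate}
\item $H^i(S,\cO_S(K_S+L))=0$ for $i>0$ and every ample Weil divisor $L$.
\item If $S$ has Picard number one, then its resolution graph is that of a complex log del Pezzo surface of Picard number one. In particular $S$ has at most $4$ singular points.
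\end{enumerate}
\end{corollary}

We do not use any classification of log del Pezzo surfaces, so the proof also gives a short route to the known case $p>5$. The theorem says nothing about surfaces with nef canonical class. Among these there are surfaces of Picard number one with arbitrarily many singular points in every positive characteristic \cite[\S4]{Ko08}.

The main point is the implication (4)$\Rightarrow$(1), and its proof runs as follows. A counterexample of least Picard number is the minimal resolution of a log del Pezzo surface of Picard number one. On it, no $(-1)$-curve meets the exceptional divisor transversally in at most two points, since such a curve could be contracted. We then study a $(-1)$-curve $C$ of least anticanonical degree. This method goes back to Miyanishi and Tsunoda and to D.-Q. Zhang \cite{Zh}, and the lemmas of \S5 are in substance theirs. In most cases $C$ leads to a cuspidal anticanonical curve on a weak del Pezzo surface. Blow-ups of such cusps are a familiar source of examples (\cite{La}, \cite{ABL}, \cite{Na}, \cite{PP}). The period map of the cuspidal curve restricts the lattice of $(-2)$-curves to five types, and each of them gives a morphism to some $X_p$. One further case leads directly to the Perles configuration.

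In \S2 we describe the three surfaces and prove (3)$\Rightarrow$(4). In \S3 we study cuspidal anticanonical curves. In \S4 we reduce to Picard number one, and in \S5 we introduce curves of least degree. The case analysis occupies \S6--\S7. Corollary \ref{cor} is proved in \S8.

Curves are irreducible, and a $(-n)$-curve is a smooth rational curve of self-intersection $-n$. Root lattices are negative definite, and the \emph{norm} of a vector $v$ is $-v^2$. We use the same letter for a configuration of $(-2)$-curves and for the lattice that it spans.

\section{Three line configurations}

A configuration is a finite set of points with a family of subsets, called lines. A \emph{realization} over a local ring $\Lambda$ assigns to them points and lines of $\PP^2_\Lambda$ with the prescribed incidences. We require that modulo the maximal ideal the points are distinct and no other incidences occur.

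The \emph{Fano} and \emph{M\"obius--Kantor} configurations have point sets $\ZZ/7$ and $\ZZ/8$ respectively, and lines $\{i,i+1,i+3\}$. The \emph{Perles} configuration \cite[\S5.5]{Gr} has points $1,\dots,9$ and lines
\begin{equation}\label{perles}
1234;\qquad 458,\ 179,\ 268,\ 359;\qquad 156,\ 378,\ 469,\ 257 .
\end{equation}
After the points of a realization are blown up, the lines have the dual graph shown in Table \ref{tab}. In \eqref{perles} the two chains of type $\sA_4$ are listed in order.

\begin{lemma}\label{real}
Up to projective equivalence, the realizations over $\Lambda$ are as follows.
\begin{enumerate}
\item Fano: one if $2=0$ in $\Lambda$, and none otherwise.
\item M\"obius--Kantor: one for each root of $t^2-t+1$.
\item Perles: one for each root of $t^2-t-1$.
\end{enumerate}
Hence for $p=2,3,5$ the configuration in Table \ref{tab} has one realization over $k$ and none over $W_2(k)$.
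\end{lemma}

\begin{proof}
These computations are classical. Write $q_i$ for the points.

(1) Take the four points off one line as a projective frame. The other three points are $(1:1:0)$, $(1:0:1)$, $(0:1:1)$, and their determinant is $-2$.

(2) Take $q_0,q_1,q_2$ as the coordinate points and $q_5=(1:1:1)$. Then
\[
q_3=(1:1:0),\quad q_7=(1:0:t),\quad q_6=(1:t:t),\quad q_4=(0:1:1-t)
\]
for some $t$. The remaining line $346$ gives $t^2-t+1=0$.

(3) Put the line $1234$ at infinity, and let $q_5=(0,0)$, $q_6=(1,0)$, $q_7=(0,1)$. Then $q_8=(1,t)$ and $q_9=(u,1)$ for some $t,u$. The lines through $q_3$ and $q_4$ give $u(t-1)=1=t(u-1)$. So $u=t$ and $t^2-t-1=0$. The points $q_3,q_4$ are the directions of slopes $t^{-1},t$.

The two equations can be written as $(t+1)^2=3t$ and, for odd $p$, as $(2t-1)^2=5$. For $p=3$, respectively $p=5$, there is therefore a single root in $k$ and no root in $W_2(k)$.
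\end{proof}

\begin{proposition}\label{nolift}
A log smooth pair that dominates $(X_p,B_p)$ does not lift to $W_2(k)$.
\end{proposition}

\begin{proof}
Let $g:Y\to Y'$ be the contraction of a $(-1)$-curve $E$. It is standard that any lifting of $Y$ is the blow-up of a lifting of $Y'$ along a section (cf.\ \cite{LS}). Let $\mathcal E$ be the exceptional divisor, and let $\mathcal A$ be a lifting of a curve $A\ne E$. Then $\cO(\mathcal A+(A\cdot E)\mathcal E)$ is a pull-back, and its canonical section descends. This gives a lifting of $g_*A$, which contains the section if $A\cdot E>0$.

Apply this to each blow-down in $Y\to X_p\to\PP^2$. A lifting of the pair gives a realization of the configuration over $W_2(k)$, contrary to Lemma \ref{real}.
\end{proof}

The next two lemmas allow us to recognize the three surfaces.

\begin{lemma}\label{numerical}
Let $V$ be a smooth rational surface with $K^2\ge0$. Let $e$ be a class with $e^2=K\cdot e=-1$, such that $e\cdot A\ge0$ for every curve $A$ with $K\cdot A\ge0$. Then $e$ is the class of a $(-1)$-curve.
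\end{lemma}

\begin{proof}
By Riemann--Roch $-K$ is effective. Since $(K-e)^2=K^2+1>0$ and $(K-e)\cdot(-K)<0$, the Hodge index theorem shows that $K-e$ is not effective. So $e$ is effective. Some component $E$ satisfies $e\cdot E<0$. Then $E^2<0$ and $K\cdot E<0$, so $E$ is a $(-1)$-curve. The class $e-E$ is orthogonal to $K$ and has square $-2-2e\cdot E\ge0$. Hence either $e=E$, or $K^2=0$ and $e=E+\lambda K$. In the second case $e^2=-1-2\lambda$ forces $\lambda=0$.
\end{proof}

\begin{lemma}\label{recog}
Let $V$ be a smooth rational surface on which the curves $A$ with $K\cdot A\ge0$ form a configuration $B$ of smooth rational curves. Assume that $(K^2,B)$ is
\[
(2,\,7\sA_1),\qquad (1,\,4\sA_2)\qquad\text{or}\qquad(0,\,2\sA_4+[3]).
\]
\begin{enumerate}
\item $(V,B)$ is obtained by blowing up a realization of the Fano, M\"obius--Kantor or Perles configuration, respectively. In the first case $p=2$. If $p=2,3,5$ respectively, then $(V,B)\cong(X_p,B_p)$.
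\item In the third case, suppose that a $(-1)$-curve $E$ with $E\cdot B=2$ passes through the intersection point of the two middle curves of a chain $\sA_4$. Then $p=5$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the first two cases $K^\perp$ is $\sE_7$ or $\sE_8$. In the third, let $G$ be the $(-3)$-curve. The lattice $\langle K,G\rangle$ is unimodular and indefinite, so its orthogonal complement is $\sE_8$. The subsystems $7\sA_1\subset\sE_7$, $4\sA_2\subset\sE_8$ and $2\sA_4\subset\sE_8$ are unique up to the Weyl group \cite{Dy}. Hence there is an isometry from the Picard lattice of the blown-up configuration onto $\Pic V$ that preserves $K$ and sends the lines to the components of $B$.

By Lemma \ref{numerical}, the exceptional classes are sent to disjoint $(-1)$-curves. Contracting these gives $\PP^2$, and the components of $B$ become lines with the required incidences. The rest follows from Lemma \ref{real}.

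(2) The group $\sE_8/2\sA_4\subset(\ZZ/5)^2$ is generated by $(1,2)$, so it is stable under $(x,y)\mapsto(y,-x)$. Thus an isometry of $\sE_8$ exchanges the two chains, and we may assume that the two curves are the lines $179$ and $268$. In the coordinates of Lemma \ref{real} they meet at $(1,1)$.

The class of $E$ is determined by its intersection numbers with $K$ and with the components of $B$. It is therefore the class of the conic through $q_3,\dots,q_7$, whose equation is
\[
x^2+y^2-(t+t^{-1})xy-x-y=0 .
\]
If this conic contains $(1,1)$, then $2t-1=t+t^{-1}=0$. Since $(2t-1)^2=5$, we get $p=5$.
\end{proof}

\section{Cuspidal anticanonical curves}

In this section the ground field is algebraically closed of any characteristic. Let $V$ be a smooth rational surface with $d=K^2\in\{1,2,3\}$, and let $Z\in|-K|$ be an irreducible curve with a cusp. The lattice $Q=K^\perp$ is $\sE_{9-d}$. Let $R$ be the configuration of $(-2)$-curves; it is disjoint from $Z$. We assume that $R$ has $9-d$ components, so that $Q/R$ is finite.

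Restriction to $Z$ gives the period map (cf.\ \cite{Lo})
\[
\varphi:Q/R\longrightarrow\Pic^0(Z)\cong\mathbb{G}_a .
\]

\begin{lemma}\label{period}
In characteristic $0$ we have $R=Q$. In any characteristic, $\varphi$ is injective unless $R=8\sA_1$.
\end{lemma}

\begin{proof}
Let $\alpha\in Q$ be a root with $\varphi(\alpha)=0$. There is an exact sequence
\[
0\to\cO(K+\alpha)\to\cO(\alpha)\to\cO_Z\to0 .
\]
The two line bundles have $\chi=0$, and $K\pm\alpha$ is not effective. If neither $\alpha$ nor $-\alpha$ were effective, both would have no cohomology, which contradicts $H^0(\cO_Z)\neq0$. So $\pm\alpha$ is a sum of $(-2)$-curves, and $\alpha\in R$.

In characteristic $0$ we have $\varphi=0$, so $R$ contains every root of $Q$.

For the second assertion it suffices to find a root in each nonzero class of $Q/R$. For an irreducible root lattice $L$ of rank $r$, every class of $L^*/L$ contains a vector of norm at most $r/2$, and of smaller norm unless $L=\sA_1$. So if $R\ne8\sA_1$, each nonzero class of $Q/R$ contains a vector of norm less than $4$. This vector is a root, because $Q$ is even.
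\end{proof}

\begin{proposition}\label{cusp}
At least one of the following holds.
\begin{enumerate}
\item There is a $(-1)$-curve $\ell$ with $\ell\cdot R=1$.
\item There is a smooth rational curve $F$ through the cusp with $F^2=0$ and $F\cdot R=1$.
\item $R$ is $7\sA_1$ or $8\sA_1$; or $p=3$ and $R$ is $3\sA_2$ or $4\sA_2$; or $p=5$ and $R=2\sA_4$.
\end{enumerate}
If $R=\sE_6$, then $(1)$ holds with $\ell$ meeting the end of a long arm.
\end{proposition}

\begin{proof}
Suppose first that $d\le2$ and that $R$ has a connected component of type $\sD$ or $\sE$, with highest root $\theta$. The class $-K-\theta$ has degree $1$ on one curve of $R$ and degree $0$ on the others. If $d=1$, it is a $(-1)$-curve by Lemma \ref{numerical}.

If $d=2$, it is effective of square $0$. It is nef, since $|\theta\cdot E|\le\sqrt3$ for every $(-1)$-curve $E$ by the Cauchy--Schwarz inequality. So it defines a $\PP^1$-fibration. The components of singular fibres have degree at most $1$ on $Z$, so they miss the cusp. The fibre through the cusp gives (2).

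By the list of root subsystems of maximal rank \cite{Dy}, the remaining possibilities are
\[
\begin{array}{ll}
d=3:& \sE_6,\quad \sA_5+\sA_1,\quad 3\sA_2;\\
d=2:& \sA_7,\quad \sA_5+\sA_2,\quad 2\sA_3+\sA_1,\quad 7\sA_1;\\
d=1:& \sA_8,\quad \sA_7+\sA_1,\quad \sA_5+\sA_2+\sA_1,\quad 2\sA_3+2\sA_1,\quad 2\sA_4,\quad 4\sA_2,\quad 8\sA_1 .
\end{array}
\]
For $2\sA_3+\sA_1$, $\sA_7+\sA_1$, $2\sA_3+2\sA_1$ and $\sA_5+\sA_2+\sA_1$, the group $Q/R$ has an element of order $4$ or $6$. These are excluded by Lemma \ref{period}. The same lemma gives the characteristic for $3\sA_2$, $4\sA_2$ and $2\sA_4$.

Apart from $7\sA_1$ and $8\sA_1$, five cases are left. Consider the following fundamental weight $\varpi$ of the first summand.
\[
\begin{array}{c|ccccc}
R&\sE_6&\sA_5+\sA_1&\sA_7&\sA_5+\sA_2&\sA_8\\ \hline
\varpi&\varpi_1\text{ or }\varpi_6&\varpi_2\text{ or }\varpi_4&\varpi_2&\varpi_3&\varpi_3
\end{array}
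\]
It has norm $1+1/d$, lies in $Q^*$, and generates $Q^*/Q\cong\ZZ/d$. For $d=3$ the two choices give the two generators. So for a suitable choice there is a class $\ell\in\Pic V$ with $K\cdot\ell=-1$ whose intersection numbers with $R$ are given by $\varpi$. Then $\ell^2=1/d-(1+1/d)=-1$, and Lemma \ref{numerical} gives (1).
\end{proof}

\section{The obstruction space}

Let $D$ be a reduced divisor with normal crossings, not necessarily simple, on a smooth projective surface $Y$. Put
\[
\Ob(Y,D)=H^0\bigl(Y,\Omega^1_Y(\log D)\otimes\cO(K_Y)\bigr).
\]
This space is Serre dual to $H^2(Y,T_Y(-\log D))$.

\begin{lemma}\label{ob}
The following hold.
\begin{enumerate}
\item If $g:Y\to Y'$ is a birational morphism of smooth surfaces and $g_*D$ has normal crossings, then $\Ob(Y,D)\subset\Ob(Y',g_*D)$.
\item If $A$ is a component of $D$ with $K_Y\cdot A<0$, then $\Ob(Y,D)=\Ob(Y,D-A)$.
\item If $Y$ has a $\PP^1$-fibration whose fibre $F$ satisfies $D\cdot F\le1$, then $\Ob(Y,D)=0$.
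\end{enumerate}
\end{lemma}

\begin{proof}
(1) A section of a locally free sheaf on $Y'$ extends over a finite set.

(2) The residue along $A$ is a section of the pull-back of $K_Y$ to the normalization of $A$, so it vanishes.

(3) On a general fibre the sheaf is an extension of two line bundles of negative degree.
\end{proof}

In Theorem \ref{main} we have $H^2(Y,\cO_Y)=0$. So (1) implies (2), by deformation theory and Grothendieck's existence theorem. Clearly (2) implies (3), and (3) implies (4) by Proposition \ref{nolift}.

It remains to show that (4) implies (1). Call a log smooth pair $(Y,D)$ a \emph{counterexample} if $K_Y+D$ is not pseudoeffective, $\Ob(Y,D)\ne0$, and $(Y,D)$ does not dominate $(X_p,B_p)$. Until the end of \S7 we assume that a counterexample exists.

\begin{proposition}\label{reduce}
Among the counterexamples with least $\rho(Y)$, there is one in which $Y$ is the minimal resolution of a log del Pezzo surface of Picard number one and $D$ is the exceptional divisor. This $Y$ is rational, and $\rho(Y)\ge3$.
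\end{proposition}

\begin{proof}
Take a counterexample with least $\rho(Y)$, and run the minimal model program for $K_Y+D$ \cite{Ta}. It ends with a dlt pair $(S,B)$ that is a Mori fibre space. By Lemma \ref{ob}(3) the base is a point. So $S$ is a log del Pezzo surface of Picard number one.

The morphism $Y\to S$ factors as $Y\xrightarrow{g}Y'\to S$, where $Y'$ is the minimal resolution. Let $D'$ be the exceptional divisor of $Y'\to S$, and let $B'$ be the proper transform of $B$. The curves of $D'$ have discrepancy at most $0$ for $(S,B)$. A contracted curve that is not in $D$ has positive discrepancy. Hence $g_*D=D'+B'$.

This divisor has simple normal crossings, by the classification of dlt surface pairs \cite[\S3.3]{Ko13}. Every component of $B'$ has negative degree on $K_{Y'}$, because $-K_S$ is ample. So Lemma \ref{ob} gives $\Ob(Y',D')\neq0$, and $(Y',D')$ is a counterexample. By minimality $Y'=Y$.

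If $Y$ were ruled over a curve of positive genus, the fibre class would be orthogonal to the rational curves of $D'$. This is impossible, since their orthogonal complement is positive definite. So $Y$ is rational. Finally $\Ob(\PP^2,0)=0$, and $\rho(Y)=2$ is excluded by Lemma \ref{ob}(3).
\end{proof}

We fix such a pair $(Y,D)$ and write $K=K_Y$. The divisor $D$ consists of $9-K^2$ smooth rational curves, and its dual graph is a forest. A curve $A\subset D$ has \emph{weight} $n_A=-A^2\ge2$. The pull-back of $-K_S$ is
\[
P=-(K+\Delta),\qquad \Delta=\sum a_AA,\qquad 0\le a_A<1 .
\]
We call $a_A$ the \emph{coefficient} of $A$, and $P\cdot e$ the \emph{degree} of a class $e$.

A curve $E\not\subset D$ has positive degree, and so $K\cdot E<0$. In particular it is a $(-1)$-curve if $E^2<0$, and then
\begin{equation}\label{deg}
P\cdot E=1-\Delta\cdot E>0 .
\end{equation}
Let $\bar E$ be the pull-back of the image of $E$ in $S$. It is a positive multiple of $P$.

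Minus the intersection matrix of $D$ has an inverse with nonnegative entries, and these entries are positive on each connected component. We write $x_A$ for the diagonal entry at $A$. Then
\begin{equation}\label{x}
x_A\ge\Bigl(n_A-\sum_{A'\text{ adjacent to }A}\frac1{n_{A'}}\Bigr)^{-1}.
\end{equation}
The coefficients solve the equations $n_Aa_A-\sum_{A'}a_{A'}=n_A-2$, where $A'$ runs over the curves adjacent to $A$. Since $a_A<1$, they do not increase when we pass to a subgraph, or lower weights while keeping them at least $2$.

We write $[n_1,\dots,n_l]$ for a chain with the given weights. We will often use the following values as lower bounds; here $T_l$ has $l$ curves.
\[
\renewcommand\arraystretch{1.4}
\begin{array}{c|c|c|c|c|c}
[n]&T_l=[3,2,\dots,2]&[4,2]&[4,2,2]&[2,4,2]&[5,2]\\ \hline
\frac{n-2}n&\frac l{2l+1},\frac{l-1}{2l+1},\dots,\frac1{2l+1}&\frac47,\frac27&\frac35,\frac25,\frac15&\frac13,\frac23,\frac13&\frac23,\frac13
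\end{array}
\]

\begin{lemma}\label{T}
If $n_A\ge3$ and $a_A<\frac12$, then $A$ is the first curve of a connected component $T_l$, and $x_A=a_A$.
\end{lemma}

\begin{proof}
Clearly $n_A=3$. A curve of weight $3$ has coefficient $\frac12$ in each of the following graphs: $[2,3,2]$; $[3,2,\dots,2,3]$; and $T_l$ with two curves of weight $2$ attached to its last curve. Hence the component is some $T_l$. On it, $a_A=(n_A-2)x_A$.
\end{proof}

\begin{definition}
A $(-1)$-curve $E$ is \emph{simple} if $E\cdot D\le2$ and $D+E$ has normal crossings.
\end{definition}

\begin{lemma}\label{nosimple}
There is no simple curve on $Y$.
\end{lemma}

\begin{proof}
Let $g:Y\to Y'$ contract a simple curve $E$. Then $g_*D$ has normal crossings. If $E\cdot D\le1$, put $B=g_*D$.

Suppose that $E\cdot D=2$. If $E\cdot A\le K\cdot A$ for all $A\subset D$, then $\bar E-E\le\Delta$. This gives $\bar E^2=\bar E\cdot E\le-1+\Delta\cdot E<0$, which is absurd. So some $A\subset D$ meets $E$ and satisfies $K_{Y'}\cdot g_*A<0$. Put $B=g_*(D-A)$.

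In both cases $(Y',B)$ is log smooth, and $\Ob(Y',B)\ne0$ by Lemma \ref{ob}. Since $g^*(K_{Y'}+B)\le K+D$, the divisor $K_{Y'}+B$ is not pseudoeffective. So $(Y',B)$ is a counterexample of smaller Picard number, a contradiction.
\end{proof}

The embedded resolution of a cusp consists of three blow-ups. Let $(V,Z,R)$ be as in \S3. We say that $(Y,D)$ is \emph{of cuspidal type} if $Y\to V$ consists of the first one, two or three of these blow-ups, and $D$ consists of $R$, the proper transform of $Z$, and all the exceptional curves but the last.

\begin{lemma}\label{notcusp}
$(Y,D)$ is not of cuspidal type.
\end{lemma}

\begin{proof}
Suppose that it is, and apply Proposition \ref{cusp}. In case (1), $\ell$ meets $Z$ once, at a smooth point, so it is simple on $Y$. In case (2) we have $F\cdot Z=2$. So the first blow-up turns $F$ into a $(-1)$-curve disjoint from the proper transform of $Z$, and this curve is simple on $Y$.

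In case (3), Lemma \ref{recog} shows that $(Y,D)$ dominates $(X_p,B_p)$, as follows.
\begin{itemize}
\item If $R=7\sA_1$ or $4\sA_2$, then $V=X_2$ or $X_3$.
\item If $R=8\sA_1$, take $A\subset R$. Then $-K_V-A$ is a $(-1)$-curve by Lemma \ref{numerical}, and contracting it gives $X_2$.
\item If $R=3\sA_2$, then $Z^2=3$. Since $D$ has weights at least $2$, there are at least two blow-ups. The first two create a fourth $\sA_2$ and give $X_3$.
\item If $R=2\sA_4$, the first blow-up gives $X_5$.\qedhere
\end{itemize}
\end{proof}

\section{Curves of least degree}

The facts in this section are known (cf.\ \cite{Zh}). We give proofs that are valid in every characteristic.

Let $\mu>0$ be the least degree of a curve not in $D$. A $(-1)$-curve of degree $\mu$ is called \emph{minimal}. We write $\chi(e)=1+\frac12e\cdot(e-K)$. A class $e$ is effective or zero as soon as $\chi(e)\ge1$ and $K-e$ is negative on some nef class.

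\begin{lemma}\label{exist}
A minimal curve exists.
\end{lemma}

\begin{proof}
Let $A$ be a curve of degree $\mu$ with $A^2\ge0$. Then $A$ is nef and $\chi(A)\ge2$. If some $(-1)$-curve $E$ is disjoint from $A$, then $\chi(A-E)\ge1$ and $A\cdot(K-A+E)<0$. So $A-E$ is effective, and $E$ is minimal.

Otherwise $K+A$ is nef, by the cone theorem and $\rho(Y)\ge3$. It is then effective or zero, and its degree is less than $\mu$. So it is supported on $D$, and being nef it is zero. Thus $-K$ is nef and $\Delta=0$. Now every $(-1)$-curve has degree $1\le\mu$.
\end{proof}

\begin{lemma}\label{irred}
Let $e$ be an effective class of degree less than $2\mu$, with $e^2<0$ and $e\cdot A\ge0$ for all $A\subset D$. Then $e$ is the class of a $(-1)$-curve.
\end{lemma}

\begin{proof}
The class $e$ is not supported on $D$. So $e=E+G$, with $E\not\subset D$ a curve and $G\ge0$ supported on $D$. Since $e\cdot G\ge0$, we have $E^2+E\cdot G<0$. Hence $E$ is a $(-1)$-curve and $E\cdot G=0$. Then $G^2=e\cdot G\ge0$, so $G=0$.
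\end{proof}

\begin{lemma}\label{Gamma}
Let $C$ be a minimal curve. Let $D_1,D_2,D_3\subset D$ be disjoint curves with $C\cdot D_i=1$. Then
\[
\Gamma=K+2C+D_1+D_2+D_3
\]
is either zero or the class of a $(-1)$-curve disjoint from $C,D_1,D_2,D_3$. Its degree is $2\mu-P^2$. For every other curve $A\subset D$,
\begin{equation}\label{GA}
\Gamma\cdot A=(n_A-2)+2C\cdot A+(D_1+D_2+D_3)\cdot A .
\end{equation}
\end{lemma}

\begin{proof}
By adjunction, \eqref{GA} holds and $\Gamma$ is orthogonal to $C$ and to each $D_i$. So $\chi(\Gamma)=1$, and $\Gamma$ is effective or zero.

Let $n_i$ be the weight of $D_i$. By \eqref{deg}, $\sum(1-2/n_i)<1$. Hence
\[
\Bigl(C+\sum D_i/n_i\Bigr)^2=\sum 1/n_i-1>0 .
\]
If $\Gamma\ne0$, the Hodge index theorem gives $\Gamma^2<0$, and Lemma \ref{irred} applies.
\end{proof}

A nef class $F$ with $F^2=0$ and $K\cdot F=-2$ defines a $\PP^1$-fibration of $Y$. Each singular fibre consists of $(-1)$-curves $E$ and curves $A\subset D$. Their multiplicities satisfy
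\begin{equation}\label{fibre}
\sum_Em_E=2+\sum_Am_A(n_A-2),\qquad P\cdot F\ge\mu\sum_Em_E .
\end{equation}
Equality holds in the second formula only if all the curves $E$ are minimal.

\section{Case: a minimal curve on a cycle, or meeting two $(-2)$-curves}

\begin{proposition}\label{cycle}
A minimal curve has intersection number at most $1$ with each connected component of $D$.
\end{proposition}

\begin{proof}
Suppose that $C$ is minimal and that $C\cdot W_0\ge2$ for a connected component $W_0$. Then $\chi(K+C+W_0)=C\cdot W_0-1\ge1$. So $K+C+W_0$ is effective or zero. Its degree is less than $\mu$, so it is supported on $D$. Hence
\[
-K\sim C+W,\qquad W=\Delta+(\bar C-C),
\]
where $W$ has integer coefficients. These coefficients are positive on every connected component that meets $C$. Since $C\cdot W=2$, we get $C\cdot D=2$, and the curves that meet $C$ have coefficient $1$ in $W$.

Outside $W_0$ we have $W=\Delta$, whose coefficients are less than $1$. So they vanish there, and $R=D-W_0$ consists of $(-2)$-curves.

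Since $C$ is not simple, it meets $D$ in a single point. Using $W\cdot A=2-n_A-C\cdot A$ and \eqref{deg}, we find two possibilities:
\begin{enumerate}
\item $W_0=[2]$ or $[3]$, and $C$ is tangent to it;
\item $W_0=[2,2]$, $[2,3]$ or $[2,4]$, and $C$ passes through its node.
\end{enumerate}
Contract $C$, and in (2) also the first curve of $W_0$. The remaining curve of $W_0$ becomes a cuspidal anticanonical curve of self-intersection $1$, $2$ or $3$. So $(Y,D)$ is of cuspidal type, contrary to Lemma \ref{notcusp}.
\end{proof}

By Lemma \ref{nosimple}, a minimal curve $C$ therefore meets $m\ge3$ curves $D_1,\dots,D_m$ of $D$, each once, and they lie in different connected components. Write $n_i,a_i,x_i$ for their invariants. Then
\begin{equation}\label{hodge}
\mu=1-\sum a_i,\qquad \frac{\mu^2}{P^2}=\bar C^2=\sum x_i-1 .
\end{equation}
A curve of $D$ adjacent to some $D_i$ is called a \emph{neighbour}. The neighbours are pairwise disjoint. Let $\beta_i$ be the number of neighbours adjacent to $D_i$, and put $\beta=\sum\beta_i$.

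\begin{proposition}\label{twotwo}
At most one of the curves $D_i$ has weight $2$.
\end{proposition}

\begin{proof}
Suppose that $n_1=n_2=2$. Then $F=2C+D_1+D_2$ defines a $\PP^1$-fibration, and $P\cdot F=2\mu$. Let $\Gamma$ be as in Lemma \ref{Gamma}, and put $n=n_3$.

\medskip
(1) The case $\Gamma=0$.

By \eqref{GA}, $m=3$, the $D_i$ are isolated in $D$, and all other curves of $D$ have weight $2$. Since $K^2=(F+D_3)^2=4-n$, there are $n+2$ of these other curves, and they lie in fibres.

Let $E$ be a $(-1)$-curve in a fibre that contains one of them. Then $E\cdot D_3=-K\cdot E=1$. Since $E$ is not simple, it meets two $(-2)$-curves $A',A''$ of this fibre. So the fibre is $2E+A'+A''$.

Counting $2C+D_1+D_2$, there are thus $(n+4)/2\ge3$ fibres of this form. Contract $E$ and $A'$ in all but three of them. We get a surface with $K^2=2$, on which the image of $D_3$ is a $(-2)$-curve. Its curves of nonnegative canonical degree form $7\sA_1$. By Lemma \ref{recog}, $(Y,D)$ dominates $(X_2,B_2)$, a contradiction.

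\medskip
(2) The case $\Gamma\neq0$.

The curve $\Gamma$ lies in a fibre. By \eqref{fibre}, $\Gamma$ is minimal and no vertical curve has weight $3$ or more. In particular $P^2=\mu$. A horizontal curve $A\neq D_3$ of weight at least $3$ would satisfy $\Gamma\cdot A>F\cdot A$ by \eqref{GA}, which is impossible. So all curves of $D$ other than $D_3$ have weight $2$.

We claim that $n=2$. If $m\ge4$, exchange the roles of $D_3$ and $D_4$. Let $m=3$. Then $\Gamma$ meets $D$ only in the neighbours, once each, so $\beta\ge3$. We have $a_i=(n_i-2)x_i$, so \eqref{hodge} and \eqref{x} give
\[
2=\sum_{i=1}^3(n_i-1)x_i\ge\sum_{i=1}^3\frac{n_i-1}{n_i-\beta_i/2}.
\]
The $i$-th term on the right is at least $\frac12$, $\frac23$, $1$ for $\beta_i=0,1,2$, and it exceeds $1$ for $\beta_i\ge3$. Since $\beta\ge3$, we must have $\beta_i=1$ and $n_i=2$ for all $i$. This proves the claim.

Thus $\Delta=0$ and $K^2=\mu=1$. Let $\theta$ be the highest root of a connected component of $D$. By Lemma \ref{numerical}, $-K-\theta$ is a $(-1)$-curve. It is minimal and meets only one connected component of $D$. This contradicts the fact that every minimal curve meets at least three.
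\end{proof}

\section{Case: a minimal curve of type $(2,3,n)$}

By \S6 and \eqref{deg}, every minimal curve $C$ has
\[
m=3,\qquad (n_1,n_2,n_3)=(2,3,n),\qquad n\in\{3,4,5\},
\]
after renumbering. Let $\Gamma$ be as in Lemma \ref{Gamma}. Contract $C$, $D_1$, $D_2$ in this order, and also $\Gamma$ if it is nonzero. We obtain a surface $V$ on which the image $Z$ of $D_3$ is a cuspidal anticanonical curve, with $Z^2=d=6-n$.

If $\Gamma=0$, then \eqref{GA} shows that $(Y,D)$ is of cuspidal type. So $\Gamma$ is a $(-1)$-curve, and $K^2=2-n$.

A curve of $D$ that is neither a $D_i$ nor a neighbour is called \emph{remote}. By \eqref{GA},
\[
\Gamma\cdot A=n_A-1\quad\text{for a neighbour},\qquad \Gamma\cdot A=n_A-2\quad\text{for a remote curve}.
\]
Since $\Delta\cdot\Gamma<1$, all these curves have weight $2$ or $3$. The $n+4-\beta$ remote curves become $(-2)$-curves on $V$; let $R$ be the configuration that they form. Since $Q=K_V^\perp$ has rank $n+3$, we have $\beta\ge1$.

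\begin{lemma}\label{primitive}
If $\beta=1$, then $R=Q=\sE_{n+3}$.
\end{lemma}

\begin{proof}
Let $Y_1$ be obtained from $Y$ by contracting $\Gamma$. Let $D^\circ$ be the image of $D_1+D_2+D_3$ and of the remote curves. Then $(Y_1,D^\circ)$ is log smooth, and $-K_{Y_1}\sim2C+D_1+D_2+D_3$. Contracting $D^\circ$ gives a log del Pezzo surface of Picard number one. So $K_{Y_1}+D^\circ$ is not pseudoeffective.

The pair $(Y_1,D^\circ)$ does not dominate $(X_p,B_p)$. By the minimality of $\rho(Y)$ we get $\Ob(Y_1,D^\circ)=0$. So the pair lifts to $W(k)$, and the $(-1)$-curve $C$ lifts with it. On the geometric generic fibre, contract $C$, $D_1$, $D_2$. This gives a triple as in \S3, in characteristic $0$, with the same lattices $R\subset Q$. Now apply Lemma \ref{period}.
\end{proof}

\begin{lemma}\label{weight2}
Every neighbour has weight $2$.
\end{lemma}

\begin{proof}
Let $N$ be a neighbour of weight $3$. Then $\Gamma\cdot N=2$, so $a_N<\frac12$. By Lemma \ref{T}, $N$ is the first curve of a component $T_l$, and the second curve is $D_1$. If $l\ge3$, the third curve is also a neighbour, and $\Delta\cdot\Gamma\ge(3l-2)/(2l+1)\ge1$. So $l=2$, $a_N=\frac25$ and $a_1=\frac15$.

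Now $\mu>0$ forces $n=3$. Any further curve of $D$ meeting $\Gamma$ would have coefficient at least $\frac15$, which is excluded by $\Delta\cdot\Gamma<1$. So $\Gamma$ meets only $N$, and $\beta=1$.

By Lemma \ref{primitive}, $R=\sE_6$. Let $\ell$ be the curve given by Proposition \ref{cusp}. Let $A_1,A_2$ be the long arm with $\ell\cdot A_1=1$, and let $A_3$ be the central curve. The curve $\ell$ misses the cusp. It also misses the image of $\Gamma$, because every $(-2)$-curve of $Y$ lies in $D$.

The image of $N$ in $V$ has self-intersection $3$ and anticanonical degree $3$, so it is anticanonical. Hence on $Y$ the curve $\ell$ meets $D$ exactly in $D_3$, $N$ and $A_1$, once each.

The divisor $F=D_3+3\ell+2A_1+A_2$ defines a $\PP^1$-fibration. The horizontal curves of $D$ are $N$ and $A_3$, with $F\cdot N=3$ and $F\cdot A_3=1$. The curve $\Gamma$ is vertical and meets no vertical curve of $D$. So its fibre is $\Gamma+E$ for a $(-1)$-curve $E$. This curve meets $D$ only in the disjoint curves $N$ and $A_3$, once each. It is simple, a contradiction.
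\end{proof}

\begin{lemma}\label{beta2}
$\beta\ge2$.
\end{lemma}

\begin{proof}
Suppose that $N$ is the only neighbour. Since $\Gamma$ is not simple, either it meets two remote curves, or it passes through the intersection point of $N$ and a remote curve. In both cases the image $N_V$ of $N$ in $V$ satisfies $N_V\cdot R\ge2$. By Lemma \ref{primitive}, the projection $\lambda$ of $N_V$ to $Q\otimes\mathbb{Q}$ is a sum of at least two fundamental weights of $\sE_{9-d}$.

The pair $(-K_V\cdot N_V,\,N_V^2)$ is $(3,1)$, $(2,0)$ or $(1,-1)$, according as $N$ is adjacent to $D_1$, $D_2$ or $D_3$. So $\lambda$ has norm
\[
\frac9d-1,\qquad \frac4d\qquad\text{or}\qquad\frac1d+1 .
\]
This is at most $2$, $\frac72$, $8$ for $d=3,2,1$. On the other hand, the inverse Cartan matrices show that a sum of two or more fundamental weights has norm at least $4$, $5$, $8$ in $\sE_6$, $\sE_7$, $\sE_8$. In $\sE_8$, equality holds only for twice the fundamental weight of norm $2$.

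Hence $n=5$, the curve $N$ is adjacent to $D_1$, and $N_V$ has intersection number $2$ with the image of one remote curve $G$. Then $G$ has weight $3$ and is adjacent to $N$. So $a_1\ge\frac17$, and $\mu\le1-\frac17-\frac13-\frac35<0$. This is absurd.
\end{proof}

Lemma \ref{beta2} holds for every minimal curve. We now show that $\beta\ge2$ is impossible too.

Let $N,N'$ be two neighbours. Then $F=2\Gamma+N+N'$ defines a $\PP^1$-fibration, and $P\cdot F=4\mu-2P^2$. The fibre that contains $C$ also contains each $D_i$ adjacent to neither $N$ nor $N'$. Let $s$ be the sum of $n_i-2$ over these $D_i$. Then \eqref{fibre} gives
\begin{equation}\label{s}
0<2P^2\le(2-s)\mu .
\end{equation}
Thus $s\le1$. It follows that $\beta_1\le1$. It also follows that, for $n\ge4$, one of any two neighbours is adjacent to $D_3$. For $n=5$ this would give $a_2+a_3\ge\frac13+\frac23$, so $n\le4$. Exchanging $D_2$ and $D_3$ if necessary when $n=3$, we may assume that $\beta_3\ge1$.

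Let $w$ be the sum of the coefficients of the remote curves of weight $3$. Since $P\cdot\Gamma\ge\mu$, we have
\begin{equation}\label{P2}
0<P^2=w+a_2-(n-2)(1-a_3)\le\mu=1-a_1-a_2-a_3 .
\end{equation}
The left inequality gives $w>0$. The right one gives
\[
w\le2-2a_2-2a_3\le\tfrac8{15}\quad(n=3),\qquad w\le3-2a_2-3a_3\le\tfrac{13}{21}\quad(n=4).
\]
So $w<\frac23$, and there is exactly one remote curve $G$ of weight $3$. Its coefficient is $w$.

\begin{proposition}\label{four}
The case $n=4$ does not occur.
\end{proposition}

\begin{proof}
Since $a_3<\frac23$, we have $\beta_3=1$. Hence $\beta=2$. Let $N'$ be the neighbour adjacent to $D_3$, and let $N$ be the other one.

\medskip
(1) The case where $N$ is adjacent to $D_1$.

Since $a_1<1-\frac13-\frac47<\frac17$, the curve $G$ is not adjacent to $N$. The divisor $N+2D_1+3C+D_2$ is a fibre, of degree $3\mu$, of a $\PP^1$-fibration, and $G$ lies in another fibre. By \eqref{fibre}, a $(-1)$-curve $E$ in that fibre is minimal. So $E$ meets two curves of weight at least $3$. It misses $D_2$, so these curves are $D_3$ and $G$.

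Hence $\mu\le1-a_3-w$, that is, $w\le a_1+a_2$. Then \eqref{P2} gives $P^2\le a_1+2a_2+2a_3-2<0$, a contradiction.

\medskip
(2) The case where $N$ is adjacent to $D_2$.

Since $a_2+a_3<1$, the connected components of $D_2$ and $D_3$ are $[3,2]$ and $[4,2]$. By \eqref{P2}, $w>\frac{16}{35}$. So $G$ is adjacent to some curve $A\subset D$.

For the fibration $F=2\Gamma+N+N'$, the horizontal curves of $D$ are the sections $D_2,D_3$ and the $2$-section $G$. By \eqref{fibre}, the $(-1)$-curves in each singular fibre have total multiplicity $2$. A vertical $(-1)$-curve $E\ne C,\Gamma$ satisfies
\begin{equation}\label{one}
E\cdot(2C+D_1+D_2+D_3)=E\cdot(\Gamma-K)=1 .
\end{equation}
The curve $C$ meets both sections. So its fibre contains a second $(-1)$-curve, and by \eqref{one} this curve meets $D_1$. These three curves form the whole fibre.

Therefore $A$ lies in a third singular fibre. By \eqref{one}, each $(-1)$-curve of this fibre meets a section. So there are two of them, each of multiplicity $1$. Since $G\cdot F=2$ and $G\cdot A=1$, one of the two misses $G$. It meets one section and at most one other curve of $D$, which is remote. So it is simple, a contradiction.
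\end{proof}

\begin{proposition}\label{three}
The case $n=3$ does not occur.
\end{proposition}

\begin{proof}
By \eqref{P2}, $w+a_1+2a_2+2a_3\le2$. Since $w\ge\frac13$ and $a_3\ge\frac25$, we get $a_2<\frac12$. If $a_3\ge\frac12$, then $a_3=\frac12$, $a_2=w=\frac13$ and $a_1=0$, so that $P^2=\mu=\frac16$. Then \eqref{hodge} and \eqref{x} give $\frac16\ge\frac12+\frac13+\frac25-1$, which is false.

So $a_3<\frac12$ as well. By Lemma \ref{T}, $D_2$ and $D_3$ are the first curves of components of type $T_l$, and $x_2=a_2$, $x_3=a_3$. Put $\nu=1-a_2-a_3\le\frac4{15}$. Then
\begin{equation}\label{nu}
\mu=\nu-a_1,\qquad P^2=w-\nu,\qquad \mu^2=(w-\nu)(x_1-\nu).
\end{equation}

\medskip
(1) The case $\beta_1=1$.

Apply \eqref{s} to the neighbours adjacent to $D_1$ and $D_3$. We get $2P^2\le\mu$, so $w\le\frac32\nu\le\frac25$. Thus $G$ is the first curve of a third component of type $T_l$.

Let $W$ be the sum of all the curves in these three components, and put $e=-2K-W$. From $K^2=-1$, $K\cdot W=3$ and $W^2=-9$ we get $e^2=K\cdot e=-1$. So $e$ is effective, of degree $2P^2\le\mu$. It has intersection number $1$ with the last curve of each of the three chains, and $0$ with all other curves of $D$. By Lemma \ref{irred}, $e$ is a minimal curve.

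The chain of $D_3$ has length at least $2$. If another of the three chains has length at least $2$, then $e$ contradicts Proposition \ref{twotwo}. Otherwise $e$ has exactly one neighbour, contrary to Lemma \ref{beta2}.

\medskip
(2) The case $\beta_1=0$.

Now $\beta_2=\beta_3=1$, so $\nu\le\frac15$. Also $a_1=0$ and $x_1=\frac12$. By \eqref{nu},
\[
\tfrac1{25}\ge\nu^2=(w-\nu)\bigl(\tfrac12-\nu\bigr)\ge\tfrac2{15}\cdot\tfrac3{10}=\tfrac1{25}.
\]
So $\nu=\frac15$ and $w=\frac13$. This means that the components of $D_2$ and $D_3$ are both $[3,2]$, and that $G$ is isolated in $D$.

Contract $C$. On the new surface $K^2=0$, and the two chains $[3,2]$ join into a chain $\sA_4$. The image of $D_1$ is a $(-1)$-curve through the intersection point of the two middle curves, and it meets no other curve coming from $D$.

There are now eight $(-2)$-curves. They form a root subsystem of maximal rank in $\langle K,G\rangle^\perp\cong\sE_8$, with a component $\sA_4$. The only such subsystem is $2\sA_4$ \cite{Dy}. By Lemma \ref{recog}, $p=5$ and $(Y,D)$ dominates $(X_5,B_5)$. This is a contradiction.
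\end{proof}

Propositions \ref{four} and \ref{three} leave no possibility for the minimal curve given by Lemma \ref{exist}. So there is no counterexample, and the proof of Theorem \ref{main} is complete.

\section{Log del Pezzo surfaces}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $D$ be the exceptional divisor of $Y\to S$. Then $K_Y+D$ is not pseudoeffective, and every curve of self-intersection at most $-2$ lies in $D$. So every birational morphism $g:Y\to X_p$ satisfies $B_p\le g_*D$. The first assertion now follows from Theorem \ref{main}.

(1) This vanishing holds on any normal projective surface with a log resolution that lifts to $W_2(k)$ together with its exceptional divisor. It is a consequence of the logarithmic Deligne--Illusie theorem; see \cite[\S2]{Kaw}.

(2) The geometric generic fibre of a lifting of $(Y,D)$ is a rational surface with the same Picard lattice and the same configuration $D$. Contracting this configuration gives a log terminal surface of Picard number one. The pull-back of its anticanonical class is positive on an ample class of the lifting, so it is a log del Pezzo surface. By the Lefschetz principle we may take it to be defined over $\mathbb{C}$. It then has at most $4$ singular points by \cite{Bel}.
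\end{proof}

\begin{remark}
The surfaces $X_2,X_3,X_5$ have Picard numbers $8,9,10$. Hence every pair as in Theorem \ref{main} lifts if $\rho(Y)\le7,8,9$ for $p=2,3,5$ respectively, and these bounds are sharp.
\end{remark}

\begin{remark}
The three obstructions are not of the same strength. By Lemma \ref{real}, $(X_2,B_2)$ has no lifting to characteristic $0$ at all. The pairs $(X_3,B_3)$ and $(X_5,B_5)$ lift over the ramified rings $W(k)[\sqrt{-3}]$ and $W(k)[\sqrt5]$. Contracting $B_p$ gives a log del Pezzo surface of Picard number one with $7$, $4$, $3$ singular points for $p=2,3,5$. So domination of $X_p$ is necessary for the failure of the four-point bound, but it is not sufficient.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABL} E. Arvidsson, F. Bernasconi and J. Lacini, \textit{On the Kawamata--Viehweg vanishing theorem for log del Pezzo surfaces in positive characteristic}, Compos. Math. \textbf{158} (2022).

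\bibitem{Bel} G. N. Belousov, \textit{Del Pezzo surfaces with log terminal singularities}, Math. Notes \textbf{83} (2008), 152--161.

\bibitem{Ber} F. Bernasconi, \textit{Kawamata--Viehweg vanishing fails for log del Pezzo surfaces in characteristic 3}, J. Pure Appl. Algebra \textbf{225} (2021).

\bibitem{CT} P. Cascini and H. Tanaka, \textit{Purely log terminal threefolds with non-normal centres in characteristic two}, Amer. J. Math. \textbf{141} (2019).

\bibitem{CTW} P. Cascini, H. Tanaka and J. Witaszek, \textit{On log del Pezzo surfaces in large characteristic}, Compos. Math. \textbf{153} (2017).

\bibitem{Dy} E. B. Dynkin, \textit{Semisimple subalgebras of semisimple Lie algebras}, Amer. Math. Soc. Transl. (2) \textbf{6} (1957), 111--244.

\bibitem{Gr} B. Gr\"unbaum, \textit{Convex polytopes}, 2nd ed., Springer, New York, 2003.

\bibitem{HK} D. Hwang and J. Keum, \textit{The maximum number of singular points on rational homology projective planes}, J. Algebraic Geom. \textbf{20} (2011), 495--523.

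\bibitem{Kaw} T. Kawakami, \textit{Bogomolov--Sommese vanishing and liftability for surface pairs in positive characteristic}, Adv. Math. \textbf{409} (2022).

\bibitem{KN} T. Kawakami and M. Nagaoka, \textit{Pathologies and liftability of Du Val del Pezzo surfaces in positive characteristic}, Math. Z. \textbf{301} (2022).

\bibitem{KM} S. Keel and J. McKernan, \textit{Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. \textbf{140} (1999), no. 669.

\bibitem{Ko08} J. Koll\'ar, \textit{Is there a topological Bogomolov--Miyaoka--Yau inequality?}, Pure Appl. Math. Q. \textbf{4} (2008).

\bibitem{Ko13} J. Koll\'ar, \textit{Singularities of the minimal model program}, Cambridge Tracts in Math. \textbf{200}, Cambridge Univ. Press, 2013.

\bibitem{La} J. Lacini, \textit{On rank one log del Pezzo surfaces in characteristic different from two and three}, arXiv:2005.14544.

\bibitem{LS} C. Liedtke and M. Satriano, \textit{On the birational nature of lifting}, Adv. Math. \textbf{254} (2014).

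\bibitem{Lo} E. Looijenga, \textit{Rational surfaces with an anticanonical cycle}, Ann. of Math. \textbf{114} (1981), 267--322.

\bibitem{Na} M. Nagaoka, \textit{Non-log liftable log del Pezzo surfaces of rank one in characteristic five}, arXiv:2109.10558.

\bibitem{PP} K. Palka and T. Pe{\l}ka, \textit{Classification of del Pezzo surfaces of rank one. I. Height 1 and 2. II. Descendants with elliptic boundaries}, arXiv:2412.21174.

\bibitem{Ta} H. Tanaka, \textit{Minimal models and abundance for positive characteristic log surfaces}, Nagoya Math. J. \textbf{216} (2014), 1--70.

\bibitem{Zh} D.-Q. Zhang, \textit{Logarithmic del Pezzo surfaces of rank one with contractible boundaries}, Osaka J. Math. \textbf{25} (1988), 461--497.

\end{thebibliography}

\end{document}
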